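# The persistence exponent of crossings in dynamical percolation is 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Run critical dynamical percolation on the triangular lattice, at the speed for which a macroscopic crossing changes at rate of order one. We prove that the crossing survives throughout $[0,t]$ with probability $\exp(-t^{2/3+o(1)})$, as predicted by Pete. The best previous bounds were exponential from below and superpolynomial from above. We also find the exponent of the principal Dirichlet eigenvalue of the crossing event, and the sharp exponent in a logarithmic Nash inequality for the killed dynamics.

## 1. Introduction

Let $\mu$ be critical site percolation on the triangular lattice, with sites drawn as hexagons. Let $(\omega_v)_{v\in\mathbb R}$ be the stationary process in which each site is resampled at rate one. Write $P_s$ for its semigroup and $\mathcal F_v$ for its filtration. Put
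$$\rho(n)=n^2\alpha_4(1,n)=n^{3/4+o(1)},$$
where $\alpha_4$ is the alternating four-arm probability.

Fix a quad $\mathcal Q$, that is, a homeomorphic image of $[0,1]^2$. Let $\mathcal C_n$ be the event that $n\mathcal Q$ has an open left-right crossing. We study the rescaled exit time
$$\tau_n=\rho(n)\inf\{v\ge0:\omega_v\notin\mathcal C_n\}.$$

### Previous results

For the square, Garban, Pete and Schramm [GPS10] showed that the correlation of the crossing event decays like $t^{-2/3+o(1)}$ on this time scale. Hammond, Mossel and Pete [HMP, Corollary 4.1] proved that
$$c\,e^{-Ct}\le \mathbb P(\tau_n>t)\le C_k\,t^{-k}\qquad\text{for every }k.$$
These bounds are uniform in $n$, and also hold in the scaling limit constructed in [GPS18].

Pete predicted the decay $\exp(-t^{2/3+o(1)})$ by a non-rigorous renormalization argument. See the discussion in [Pe], which solves the corresponding near-critical problem. To my knowledge, neither bound of [HMP] had been improved. In particular, it was not known whether the decay is exponential.

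### New results

**Theorem 1.** For every quad and every $\varepsilon>0$ there is $m_0$ such that, whenever $m:=\min(t,\rho(n))\ge m_0$,
$$t\,m^{-1/3-\varepsilon}\le-\log\mathbb P(\tau_n>t)\le t\,m^{-1/3+\varepsilon}.$$
In particular, $\mathbb P(\tau_n>t)=\exp(-t^{2/3+o(1)})$ as $t\to\infty$, uniformly over $n$ with $\rho(n)\ge t$.

**Corollary 2.** In the scaling limit of dynamical percolation, a fixed quad is crossed at all times in $[0,t]$ with probability $\exp(-t^{2/3+o(1)})$.

Let $\mathcal E_n(f)=\rho(n)^{-1}\sum_x\mu(\operatorname{Var}_x f)$ be the Dirichlet form of the rescaled dynamics.

**Corollary 3.**

1. The smallest eigenvalue of $\mathcal E_n$ on functions vanishing off $\mathcal C_n$ is $n^{-1/4+o(1)}$. With rate-one clocks it is therefore $n^{1/2+o(1)}$.
2. For every $\alpha>1/2$ there is $C$ such that, for all large $n$ and all $f\neq0$ vanishing off $\mathcal C_n$,
$$\|f\|_2^2\le C\,\mathcal E_n(f)\,\log^{\alpha}\!\big(e\|f\|_\infty^2/\|f\|_2^2\big).$$
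For $0\le\alpha<1/2$ there is no such $C$.

### Method

We follow the scheme of Löcherbach, Loukianov and Loukianova [LLL]. They read an exit-time tail as the Laplace transform of the spectral measure of the killed generator, and convert this into a Nash inequality. Following [CG], they bound the tail itself by a deviation inequality for occupation times.

Their deviation inequality comes from a mixing rate. The main work here is to prove one of the right strength from the geometry of percolation.

The exponent has a simple explanation. Up to time $t$, boxes of side $n/N$ with $N=t^{4/3}$ are essentially frozen. Each has influence about $N^{-5/4}$ on the crossing. The squared influences sum to $N^{-1/2}$, which suggests Gaussian concentration at speed $N^{1/2}=t^{2/3}$.

The difficulty is that the conditional influences are random, and are not uniformly controlled at this level of probability. We deal with this by greedily discarding the information in regions where conditional arm probabilities are too large. Successive discards depend on disjoint sets of sites, so their probabilities multiply. A discarded region of radius $r$, measured in boxes, costs about $\exp(-r^{1/2})$. By a three-arm argument, its effect on the crossing is at most about $(r/N)^{2/3}$. Since $2/3>1/2$, the discarded regions are harmless.

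Bounding fluctuations of conditional crossing probabilities by pivotal probabilities is an idea from [AGMT, Va]. The union bound over runs of a greedy algorithm is in the spirit of [MT].

## 2. Known facts

Distances are graph distances. Write $\Lambda(x,r)$ for the ball, and $A(x;r,R)=\{y:r\le|y-x|\le R\}$ for the annulus. An *arm* is a monochromatic path in an annulus joining its two boundaries. We use three events in $A(x;r,R)$.

- $A_2(x;r,R)$: there are an open arm and a closed arm.
- $A_3(x;r,R)$: there are an open arm and two disjoint closed arms.
- $A_4(x;r,R)$: there are four arms of alternating colours.

Let $\alpha_k(r,R)$ be their $\mu$-probabilities. By duality, $A_4$ holds if and only if two distinct open clusters of the annulus contain arms. The same is true with closed clusters. This gives a rerouting rule.

**(R)** If $A_4(x;r,R)$ fails, then any monochromatic path in $\Lambda(x,R)$ that visits $\Lambda(x,r)$ and has both ends at distance $R$ from $x$ can be replaced by a path in $A(x;r,R)$ with the same colour and ends.

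Besides planar duality, RSW and Harris's inequality, we use the following results.

**(F1)** [Ke, SW, No] The $\alpha_k$ are quasi-multiplicative. For $k=2,3,4$, we have $\alpha_k(r,R)=(r/R)^{(k^2-1)/12+o(1)}$ as $R/r\to\infty$, uniformly in $r\geq1$. Hence, for every $\eta>0$ and $1\le r\le R$,
$$c_\eta(R/r)^{3/4-\eta}\le\rho(R)/\rho(r)\le C_\eta(R/r)^{3/4+\eta}.\tag{1}$$

**(F2)** [TV, Theorem 1.4(2)] If $s\ge1/\rho(a)$ and $a\le r\le R$, then
$$\|P_s\mathbf 1_{A_k(x;r,R)}\|_{L^2(\mu)}\le C\alpha_k(r,R).$$
The squared norm is the probability that the event holds at both times $0$ and $2s$. The result is stated there for square annuli. Changing the radii by bounded factors gives this form.

**(F3)** [Ke, No] For $1/2<p\le3/4$ there is a length $L(p)$ with $(p-\frac12)\rho(L(p))\asymp1$ and the following property. At parameter $p$, an $r\times3r$ lattice parallelogram has a closed crossing in the short direction with probability at most $Ce^{-cr/L(p)}$.

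## 3. Static estimates

Fix $\eta\in(0,1/100)$ and set
$$e_k=\frac{k^2-1}{12}-\eta,\qquad \theta=\frac54-2\eta,\qquad\gamma=2\theta-2=\frac12-4\eta,\qquad\beta=\frac34+\eta.$$
We will use that $e_4-e_2=1$ and $\gamma<e_3<1$.

Let $M\ge100$ be a large integer. A *scale* is a power of $M$. In lattice coordinates, an *$r$-block* is a set $x+\{0,\dots,r-1\}^2$ with corner $x\in r\mathbb Z^2$. In this section constants depend only on $\mathcal Q,\eta,M$, unless indicated.

### 3.1 Tests

A *test* is a triple $\sigma=(k,r,x)$, where $k\in\{2,3,4\}$, $r=r_\sigma$ is a scale, and $x=x_\sigma\in r\mathbb Z^2$. Define
$$h_\sigma=\frac1{|\Lambda(0,r)|}\sum_{z\in\Lambda(0,r)}\mathbf 1_{A_k(x+z;8r,Mr)},\qquad\lambda_\sigma=M^{-e_k},\qquad B_\sigma=\Lambda(x,2Mr).$$
The *support* of $\sigma$ is the union of the annuli in this sum.

For a site $y$, let $\sigma_k(y,r)=(k,r,x)$, where $x$ is the corner of the $r$-block containing $y$. Its support lies in $A(y;5r,2Mr)$, and
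$$h_{\sigma_k(y,r)}=1\quad\text{on }A_k(y;5r,2Mr).\tag{2}$$
For fixed $y$, these annuli are disjoint for different scales $r$.

By (F1) and (F2), we can fix $M$ so large that
$$\mu(h_\sigma)\le\|P_sh_\sigma\|_{L^2(\mu)}\le\lambda_\sigma/4\qquad\text{if } s\ge1/\rho(a)\text{ and }r_\sigma\ge a.\tag{3}$$

For large $n$, choose a scale $b\asymp n$ such that every crossing of $n\mathcal Q$ gives an open lattice path of diameter greater than $10b$. Consider the $b\times3b$ and $3b\times b$ parallelograms that are unions of $b$-blocks and lie within distance $10b$ of $n\mathcal Q$. There are boundedly many. Let $E$ be the event that one of them has an open crossing in the short direction, and put
$$F=\frac1{|\Lambda(0,b)|}\sum_{z\in\Lambda(0,b)}\mathbf 1_{E+z}.$$
Every translate $E+z$ in this sum contains $\mathcal C_n$. By RSW and Harris's inequality, there is $\kappa>0$ such that
$$F=1\text{ on }\mathcal C_n,\qquad\mu(F)\le1-4\kappa.\tag{4}$$

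We work on a torus whose side is a power of $M$, of order $n$, and large enough that all the regions involved embed in it. We use only tests of scale less than $b$. We also introduce a symbol $\star$, with $h_\star=F$, $r_\star=b$, and $B_\star$ equal to the whole torus.

### 3.2 Influences are controlled by smaller tests

For a set $D$ of sites, let $I_Df(\omega)$ be the oscillation of $f$ over the configurations that agree with $\omega$ off $D$.

**Lemma 4.** Let $\zeta$ be a test or $\star$, let $R=r_\zeta$, and let $D$ be an $a$-block for a scale $a\le R$. Then there are coefficients $c_S\ge0$ with
$$I_Dh_\zeta\le\sum_Sc_S\prod_{\sigma\in S}h_\sigma,\qquad\sum_Sc_S\prod_{\sigma\in S}\lambda_\sigma\le C(a/R)^\theta.$$
Each $S$ is a possibly empty set of tests, with scales in $[a,R)$ and pairwise disjoint supports contained in $B_\zeta$. Moreover, $I_Dh_\zeta\equiv0$ for all but $C(R/a)^2$ blocks $D$.

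*Proof.* The last assertion is clear. So assume that $D$ meets the support of $h_\zeta$, and fix $y\in D$.

The function $h_\zeta$ is an average of indicators of events $E_z$. Each $E_z$ is a Boolean combination of boundedly many events of the following kinds, each with its own domain $\Delta$:

- (a) an open crossing of a parallelogram;
- (b) one arm, or two disjoint arms, of a given colour in an annulus;
- (c) the event $A_4$ in an annulus.

Let $d_z$ be the distance from $y$ to the union of the boundaries of these domains. Consider the annuli $\mathcal A_r=A(y;5r,2Mr)$ for scales $a\le r\le R/M^2$. They lie in $B_\zeta$.

*Claim. Suppose $I_D\mathbf 1_{E_z}=1$. Then, for all but at most one of these $r$, the event $A_2$ holds in $\mathcal A_r$, and so does $A_4$ if $2Mr<d_z$.*

The block $D$ is pivotal for one of the events (a)–(c). Note that $2Mr<d_z$ implies that $\Lambda(y,2Mr)$ lies in the interior of its domain $\Delta$.

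In cases (a) and (b), giving $D$ the favourable colour produces a crossing or an arm through $D$. Giving $D$ the opposite colour produces an obstruction of that colour through $D$. In case (a), the obstruction is a transversal crossing. In case (b), by Menger's theorem and duality, it is a circuit around the annulus with at most one site of the wrong colour.

Both paths have diameter at least $R-1$, so both cross every $\mathcal A_r$. Discard the annulus containing the wrong-coloured site, if there is one. Then $A_2$ holds in every remaining annulus.

Suppose that $A_4$ fails in a remaining annulus with $2Mr<d_z$. By (R), the obstruction can be rerouted to avoid $D$. The rerouting takes place inside a ball contained in $\Delta$, so it preserves endpoints and winding numbers. This contradicts pivotality.

In case (c), suppose that $\mathcal A_r$ has no open arm. Then no open cluster crossing $\Delta$ can meet or neighbour $D$, whatever the colours in $D$. So $D$ is not pivotal. The same argument applies to closed arms, and therefore $A_2$ holds. If $2Mr<d_z$ and $A_4$ fails in $\mathcal A_r$, then by (R) the open connections between boundary sites of $\Delta$ do not depend on $D$. Again $D$ is not pivotal. This proves the claim.

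By the claim and (2), $I_D\mathbf 1_{E_z}$ is bounded by a sum, over the choice of the omitted scale, of products of test functions. We use $\sigma_4(y,r)$ when $2Mr<d_z$, and $\sigma_2(y,r)$ otherwise. Put $u_z=\min(R,\max(a,d_z))$. Each corresponding product of the $\lambda_\sigma$ is at most
$$C(a/u_z)^{e_4}(u_z/R)^{e_2}=C(a/R)^{e_4}\,R/u_z.$$

The boundaries consist of boundedly many segments. Hence the proportion of $z$ with $d_z\le u$ is at most $Cu/R$ for $u\geq 1$, and the average of $R/u_z$ is at most $C(1+\log(R/a))$. The total weight is therefore at most
$$C(1+\log(R/a))^2(a/R)^{e_4}\le C(a/R)^\theta.\qquad∎$$

Throughout, we use that $P_s(fg)=P_sf\cdot P_sg$ when $f$ and $g$ depend on disjoint sets of sites. We also use that $P_s$ maps product measures to product measures.

**Lemma 5.** Let $\zeta,R,a$ be as in Lemma 4. Let $\nu$ be a product measure, $s>0$ and $q\ge2$. Suppose that

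- $I_Dg\le L\,P_sI_Dh_\zeta$ for every $a$-block $D$;
- $\|P_sh_\sigma\|_{L^q(\nu)}\le\lambda_\sigma$ for every test with scale in $[a,R)$.

Then $\|g-\nu(g)\|_{L^q(\nu)}\le C_qL(a/R)^{\gamma/2}$.

*Proof.* By Lemma 4 and independence, $\|I_Dg\|_{L^q(\nu)}\le CL(a/R)^\theta$. Reveal the $a$-blocks one at a time. The martingale difference at $D$ has $L^q$ norm at most $\|I_Dg\|_{L^q(\nu)}$. The inequalities of Burkholder and Minkowski give
$$\|g-\nu(g)\|_q^2\le C_q\sum_D\|I_Dg\|_q^2\le C_qL^2(a/R)^{2\theta-2}.\qquad∎$$

### 3.3 The effect of holes

Let $\mathcal H$ be a set of tests. We call the balls $B_\sigma$, $\sigma\in\mathcal H$, *holes*. We now define a quantity that bounds the effect on $F$ of arbitrary changes inside the holes.

For a site $x$ and a scale $r\le b$, let $L(x,r)$ be the smallest scale $r'\in[r,b)$ with $h_{\sigma_3(x,r')}<1$. Set $L(x,r)=b$ if there is none. This is a function of the configuration. Put $L_\sigma=L(x_\sigma,Mr_\sigma)$.

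Let $\operatorname{size}(S)$ be the number of rows plus the number of columns that meet $S$. This is monotone and subadditive in $S$. For a scale $a\le b$, an $a$-block $D$ and a product measure $\nu$, define
$$Z_D=\frac1a\operatorname{size}\Big(\bigcup_{\sigma\in\mathcal H:\ x_\sigma\in D,\ r_\sigma<a}\Lambda\big(x_\sigma,2M(L_\sigma\wedge a)\big)\Big),$$
$$w(a;\mathcal H,\nu)=(a/b)^\gamma\sum_{a\text{-blocks }D}\nu(Z_D)+\sum_{\sigma\in\mathcal H:\ r_\sigma\ge a}(r_\sigma/b)^\gamma.$$
Note that $0\le Z_D\le C$, and that $Z_D$ depends only on sites within distance $2a$ of $D$.

**Lemma 6.** There is a constant $C_0\geq1$ with the following properties.

1. Let $a<a'\le b$ be scales. If $\nu(h_\sigma)\le\lambda_\sigma$ for all tests with scale in $[a,a')$, then $w(a';\mathcal H,\nu)\le C_0\,w(a;\mathcal H,\nu)$.
2. If a product measure $\nu'$ has the same marginals as $\nu$ outside the holes, then $\nu'(F)\le\nu(F)+C_0\,w(b;\mathcal H,\nu)$.

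*Proof.* (1) For scales $a\le r\le r'\le a'$, disjointness of supports gives $\nu(L(x,r)\ge r')\le(r/r')^{e_3}$. Summing over $r'$, and using $\gamma<e_3<1$, we get
$$\nu\big(L(x,r)\wedge a'\big)\le Ca'(r/a')^\gamma.\tag{5}$$
So a hole with $a\le r_\sigma<a'$ contributes at most $C(r_\sigma/a')^\gamma$ to the sum of $\nu(Z_{D'})$ over $a'$-blocks $D'$.

Now fix an $a$-block $D$. The variable $L_D:=L(x,a)$ is the same for all $x\in D$. It depends only on sites at distance at least $5a$ from $D$, so it is independent of $Z_D$. We claim that
$$\operatorname{size}\Big(\bigcup_{\sigma\in\mathcal H:\ x_\sigma\in D,\ r_\sigma<a}\Lambda\big(x_\sigma,2M(L_\sigma\wedge a')\big)\Big)\le CZ_D\,(L_D\wedge a').$$
If all these $L_\sigma$ are less than $a$, the left side equals $aZ_D$. Otherwise $Z_D\ge1$, and every $L_\sigma\ge a$ equals $L_D$. The union then lies in a ball of radius $C(L_D\wedge a')$. This proves the claim.

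By independence and (5), these holes together contribute at most $C(a/a')^\gamma\nu(Z_D)$. Sum all contributions and multiply by $(a'/b)^\gamma$. The terms with $r_\sigma\ge a'$ are unchanged.

(2) Couple $\omega\sim\nu$ and $\omega'\sim\nu'$ so that they agree outside the holes. Suppose that $\omega'\in E+z$ and $\omega\notin E+z$. Then one of the translated parallelograms $\Delta$ has an open crossing in $\omega'$ but not in $\omega$. Say that this crossing goes from left to right.

Consider the leftmost closed top-bottom crossing of $\Delta$ in $\omega$. Each of its sites is on the left side, or is adjacent to an open path to the left side. The open crossing of $\omega'$ meets it at a site $u$, which must lie in some hole $B_\sigma$. Thus in $\omega$ there are three arms from $u$ to $\partial\Delta$: two disjoint closed arms and an open arm.

It follows that $\Lambda(x_\sigma,2ML_\sigma(\omega))$ meets $\partial\Delta$. This is clear if $L_\sigma=b$. If $L_\sigma<b$ and the ball missed $\partial\Delta$, the three arms would cross $A(x_\sigma;5L_\sigma,2ML_\sigma)$. By (2), this would contradict the definition of $L_\sigma$.

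For any set $S$, the proportion of $z\in\Lambda(0,b)$ for which one of the translated boundaries meets $S$ is at most $C\operatorname{size}(S)/b$. Hence
$$F(\omega')-F(\omega)\le C\sum_{b\text{-blocks }D}Z_D(\omega).$$
Take expectations. ∎

## 4. The upper bound on the survival probability

### 4.1 Parameters

Fix an integer $J\ge2$ and put $q=100J$. Let $C_1\geq1$ be the constant defined in Step 3 of Section 4.3. It depends only on $\mathcal Q,\eta,M$. Choose $\delta\in(0,1)$ with
$$J\delta\le\tfrac12\min_\sigma\lambda_\sigma^q,\qquad(J+C_0^2C_1^J)\delta\le\kappa.\tag{6}$$
Unnumbered constants may now also depend on $J$ and $\delta$.

Let $t\le\rho(n)$ be large, and put $T=t/\rho(n)$. Let $K$ be the largest power of $M$ with $K^{(J+3)\beta}\le t$. Define
$$a_j=bK^{j-J-1}\quad(-1\le j\le J+1),\qquad s_j=1/\rho(a_{j-2})\quad(1\le j\le J+1).$$
Also set $s_0=\infty$, with $P_\infty f=\mu(f)$.

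By (1), $K^{J+3}\le Cn$. Hence $a_{-1}\ge cK$, and all the $a_j$ are scales. Again by (1), the $s_j$ decrease when $K$ is large, and
$$T/s_j\ge cK^{j\beta}\qquad(j\geq1).\tag{7}$$

A test has *level* $i\in\{0,\dots,J\}$ if its scale lies in $[a_i,a_{i+1})$. Let $\mathcal T_j$ consist of $\star$ and all tests of level at least $j$. For $\sigma$ of level $i$ and $0\le j\le i+1$, put
$$g_{\sigma,j}=P_{s_j-s_{i+1}}\big[(P_{s_{i+1}}h_\sigma)^q\big].$$
Put also $g_{\star,j}=P_{s_j}F$. The mean $\bar g_\sigma=\mu(g_{\sigma,j})$ does not depend on $j$. We have
$$g_{\sigma,j-1}=P_{s_{j-1}-s_j}g_{\sigma,j},\qquad(P_{s_j}h_\sigma)^q\le g_{\sigma,j},\qquad I_Dg_{\sigma,j}\le q\,P_{s_j}I_Dh_\sigma.\tag{8}$$
The second relation is Jensen's inequality. The third follows from $I_DP_sf\le P_sI_Df$, together with $I_D(f^q)\le qI_Df$ for $0\le f\le1$.

Let $\sigma$ have level $i$. By (3), Lemma 5 applies to $P_{s_{i+1}}h_\sigma$, with exponent $2$, measure $\mu$ and $a=a_{i-1}$. So this function has standard deviation at most $CK^{-\gamma/2}$. For large $K$ it follows that
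$$\bar g_\sigma\le(\lambda_\sigma/4)^q+CqK^{-\gamma/2}\le\lambda_\sigma^q/2.\tag{9}$$

### 4.2 Forecasting with discarded information

Fix a target time $v$. We forecast $\omega_v$ in $J$ stages. Stage $j$ uses $\omega_{v-s_j}$, and either fails or succeeds. The construction stops at the first failure.

A successful stage $j$ produces a set of tests $\mathcal H_j\supseteq\mathcal H_{j-1}$ and a product measure $\nu_j$. Write
$$H_j=\bigcup_{\sigma\in\mathcal H_j}B_\sigma,\qquad\varphi_j=\nu_jP_{s_j}.$$
For $j\ge1$, the marginals of $\nu_j$ outside $H_j$ will be the point masses at $\omega_{v-s_j}(x)$. Success will guarantee
$$\nu_j(g_{\sigma,j})\le\bar g_\sigma+j\delta\quad\text{for all }\sigma\in\mathcal T_j,\tag{S1}$$
$$w(a_j;\mathcal H_j,\varphi_j)\le C_1^j\delta.\tag{S2}$$
By (6), (8) and (9), condition (S1) implies
$$\varphi_j(h_\sigma)\le\lambda_\sigma\quad\text{for all tests of level at least }j.\tag{10}$$
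We start with $\mathcal H_0=\emptyset$ and $\nu_0=\mu$, which satisfy (S1) and (S2).

**Description of stage $j$.** Put
$$a=a_j,\qquad N=b/a_j,\qquad\nu=\nu_{j-1}P_{s_{j-1}-s_j},\qquad g_\sigma=g_{\sigma,j}.$$
Condition on $\mathcal F_{v-s_{j-1}}$, with no conditioning if $j=1$. The variables $\omega_{v-s_j}(x)$, $x\notin H_{j-1}$, are then independent, and have the marginals of $\nu$.

Enumerate the $a$-blocks as $D_1,D_2,\dots$. For a set $H\supseteq H_{j-1}$, obtain $\nu^{H,l}$ from $\nu$ by replacing the marginal at each site
$$x\in(D_1\cup\dots\cup D_l)\setminus H$$
with the point mass at $\omega_{v-s_j}(x)$. Let $\nu^H$ be the last of these measures. For deterministic $H$, the sequence $\nu^{H,l}(g_\sigma)$ is a martingale in $l$.

Say that $\sigma\in\mathcal T_j$ is *violated for $H$* if
$$\max_l\nu^{H,l}(g_\sigma)>\nu(g_\sigma)+\delta.$$

Run the following algorithm, starting from $H=H_{j-1}$.

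> While some element of $\mathcal T_j$ is violated for $H$, select a violated $\sigma$ of smallest scale, breaking ties by a fixed rule. Replace $H$ with $H\cup B_\sigma$.

A selected element is never violated again, so the algorithm stops. Let $\mathbf s=(\sigma_1,\dots,\sigma_k)$ be the list of selected elements. Set
$$V(\mathbf s)=\sum_{i=1}^k(r_{\sigma_i}/a)^\gamma,\qquad\mathcal H_j=\mathcal H_{j-1}\cup\{\sigma_1,\dots,\sigma_k\},\qquad\nu_j=\nu^{H_j}.$$
Nothing is violated at the end, so (S1) holds by (8) and (S1) for stage $j-1$.

The stage *succeeds* if $V(\mathbf s)\le\delta N^\gamma$ and (S2) holds. The first condition ensures that $\star$ was not selected.

### 4.3 A stage rarely fails

**Proposition 7.** Let $K$ be large. On the event that the earlier stages succeeded, the conditional probability given $\mathcal F_{v-s_{j-1}}$ that stage $j$ fails is at most $\exp(-cK^{(J+1-j)\gamma})$.

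*Proof.* All probabilities in this proof are conditional as above.

**Step 1: one selection.** Fix a deterministic $H\supseteq H_{j-1}$ and $\sigma\in\mathcal T_j$. Let $G(\sigma,H)$ be the event that

- $\sigma$ is violated for $H$, and
- no test in $\mathcal T_j$ of smaller scale with support in $B_\sigma$ is violated for $H$.

This event depends only on $\omega_{v-s_j}$ restricted to $B_\sigma\setminus H$. We bound its probability in two ways.

First, (S1) for stage $j-1$, together with (6), (8) and (9), gives
$$\|P_{s_j}h_{\sigma'}\|_{L^q(\nu)}^q\le\nu(g_{\sigma',j})\le\lambda_{\sigma'}^q$$
for all tests $\sigma'$ of level at least $j-1$. Apply Lemma 5 with blocks of side $a_{j-1}$. It gives $\|g_\sigma-\nu(g_\sigma)\|_{L^q(\nu)}\le CK^{-\gamma/2}$. Our martingale has the law of a sequence of conditional expectations of $g_\sigma$ under $\nu$. By Doob's inequality,
$$\mathbb P(G(\sigma,H))\le CK^{-q\gamma/2}.\tag{11}$$

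Second, stop the martingale at the first $l$ at which one of the smaller tests $\sigma'$ in the definition of $G(\sigma,H)$ satisfies $\nu^{H,l}(g_{\sigma'})>\nu(g_{\sigma'})+\delta$. On $G(\sigma,H)$ it is never stopped.

If it has not stopped by time $l-1$, then all these tests satisfy $\nu^{H,l-1}(g_{\sigma'})\le\lambda_{\sigma'}^q$. By (8), they satisfy $\nu^{H,l-1}(P_{s_j}h_{\sigma'})\le\lambda_{\sigma'}$. Hence (8) and Lemma 4 give
$$|\nu^{H,l}(g_\sigma)-\nu^{H,l-1}(g_\sigma)|\le q\,\nu^{H,l-1}(P_{s_j}I_{D_l}h_\sigma)\le C(a/r_\sigma)^\theta.$$
Only a deterministic set of at most $C(r_\sigma/a)^2$ increments can be nonzero. The maximal Azuma–Hoeffding inequality gives
$$\mathbb P(G(\sigma,H))\le\exp\big(-c(r_\sigma/a)^\gamma\big).\tag{12}$$

Take the geometric mean of (11) and (12). Since $q\gamma/4>6J$, there is $c_1>0$ such that, for large $K$,
$$\mathbb P(G(\sigma,H))\le K^{-6J}\exp\big(-2c_1(r_\sigma/a)^\gamma\big).\tag{13}$$

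**Step 2: the whole run.** Fix a deterministic list $\mathbf u=(\sigma_1,\dots,\sigma_k)$, and put
$$H^i=H_{j-1}\cup B_{\sigma_1}\cup\dots\cup B_{\sigma_i}.$$
If $\mathbf s=\mathbf u$, then $G(\sigma_i,H^{i-1})$ occurs for every $i$. These events depend on the pairwise disjoint sets $H^i\setminus H^{i-1}$, so they are independent. By (13),
$$\mathbb P(\mathbf s=\mathbf u)\le K^{-6Jk}e^{-2c_1V(\mathbf u)}.$$
Since $|\mathcal T_j|\le CK^{2J}$, we get, for large $K$,
$$\sum_{\mathbf u}\mathbb P(\mathbf s=\mathbf u)^{1/2}e^{c_1V(\mathbf u)}\le\sum_{k\ge0}(CK^{-J})^k\le2.\tag{14}$$
In particular,
$$\mathbb P(V(\mathbf s)>\delta N^\gamma)\le2e^{-c_1\delta N^\gamma}.\tag{15}$$

**Step 3: the old holes.** The new holes have scale at least $a$. So the functions $Z_D$, for $a$-blocks $D$, are determined by $\mathcal H_{j-1}$. For deterministic $H\supseteq H_{j-1}$, put
$$U^H=\sum_D\nu^H(P_{s_j}Z_D).$$
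Its mean is $U=\sum_D\varphi_{j-1}(Z_D)$, which does not depend on $H$.

The summands are nonnegative and bounded by a constant depending only on $M$. They split into boundedly many classes of independent variables. Hölder's inequality over the classes and convexity of the exponential give
$$\mathbb Ee^{U^H}\le e^{C_2U},$$
where $C_2\geq1$ depends only on $M$. Thus $\mathbb P(U^H>C_2U+\delta N^\gamma)\le e^{-\delta N^\gamma}$.

To pass to the random set $H_j$, sum over the possible lists and use Cauchy–Schwarz and (14). This gives
$$\mathbb P(U^{H_j}>C_2U+\delta N^\gamma)\le2e^{-\delta N^\gamma/2}.\tag{16}$$

Outside the events in (15) and (16),
$$w(a_j;\mathcal H_j,\varphi_j)\le C_2\,w(a_j;\mathcal H_{j-1},\varphi_{j-1})+2\delta\le(C_0C_2C_1^{j-1}+2)\delta.$$
The last inequality uses Lemma 6(1), with (10) and (S2) for stage $j-1$. So (S2) holds with $C_1:=C_0C_2+2$. Since $N=K^{J+1-j}\ge K$, the proposition follows. ∎

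Suppose that all $J$ stages succeed. The conditional law of $\omega_v$ given $\mathcal F_{v-s_J}$ is a product measure, with the same marginals as $\varphi_J$ outside $H_J$. Both parts of Lemma 6, together with (10), (S1) for $\star$, (S2) and (6), give
$$\mathbb E[F(\omega_v)\mid\mathcal F_{v-s_J}]\le\mu(F)+J\delta+C_0^2C_1^J\delta\le\mu(F)+\kappa.\tag{17}$$

### 4.4 The deviation inequality

**Proposition 8.** For large $t\le\rho(n)$,
$$\mathbb P\Big(\frac1T\int_0^TF(\omega_v)\,dv\ge\mu(F)+3\kappa\Big)\le C\exp(-cK^{J\gamma}).$$

*Proof.* We begin with a general bound. Let $Y_v\in[0,1]$ be a jointly measurable adapted process with $\mathbb E[Y_v\mid\mathcal F_{v-s}]\le\pi$ for all $v$. Then, for $\chi,u>0$,
$$\mathbb P\Big(\int_0^TY_v\,dv\ge uT\Big)\le\exp\Big(-\chi u\frac Ts+(e^\chi-1)\pi\Big(\frac Ts+1\Big)\Big).\tag{18}$$
To see this, put $k=\lceil T/s\rceil$. For each offset $o\in[0,s)$, successive conditioning gives
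$$\mathbb E\exp\Big(\chi\sum_{i=0}^{k-1}Y_{o+is}\Big)\le\exp\big((e^\chi-1)\pi k\big).$$
Average over $o$ using Jensen's inequality, and then apply Markov's inequality.

Let $Y^j_v$ be the indicator that the construction for target $v$ fails at stage $j$. Let $Y^0_v$ be $F(\omega_v)$ times the indicator that all stages succeed. Then $F(\omega_v)\le\sum_{j=0}^JY_v^j$. On the event in the proposition, either $Y^0$ has time average at least $\mu(F)+2\kappa$, or some $Y^j$ with $j\ge1$ has time average at least $\kappa/J$. We bound the probability of each case.

*The case $j=0$.* Success of all stages is $\mathcal F_{v-s_J}$-measurable. By (17), we may apply (18) with $s=s_J$, $\pi=\mu(F)+\kappa$ and $\chi=\kappa/4$. By (7), the resulting bound is $C\exp(-cK^{J\beta})$.

*The case $j=1$.* Proposition 7 and Markov's inequality give the bound $C\exp(-cK^{J\gamma})$.

*The case $2\le j\le J$.* Apply (18) with $s=s_{j-1}$, with $\pi$ the bound of Proposition 7, and with $e^\chi=1/\pi$. By (7), the resulting bound is
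$$\exp\big(-cK^{(j-1)\beta+(J+1-j)\gamma}\big).$$

Since $\beta>\gamma$, each of these bounds is at most $C\exp(-cK^{J\gamma})$. ∎

### 4.5 Conclusion

By (4), the event $\{\tau_n>t\}$ is contained in the event of Proposition 8. Moreover,
$$K^{J\gamma}\ge c\,t^{J\gamma/((J+3)\beta)}.$$
This exponent tends to $2/3$ as $\eta\to0$ and $J\to\infty$. Hence, for every $\varepsilon>0$,
$$\mathbb P(\tau_n>t)\le\exp(-t^{2/3-\varepsilon})\qquad\text{for }t_0(\varepsilon)\le t\le\rho(n).\tag{19}$$

Now let $t>\rho(n)$, with $n$ large. The crossing event depends on $O(n^2)$ sites. On these sites, the transition density over unscaled time $3\log n$ is at most $(1+n^{-3})^{Cn^2}\le2$ with respect to $\mu$.

The interval $[0,t/\rho(n)]$ contains $k\ge ct/(\rho(n)\log n)$ unit intervals separated by gaps of length $3\log n$. The Markov property and (19) give
$$\mathbb P(\tau_n>t)\le\big(2\exp(-\rho(n)^{2/3-\varepsilon})\big)^k\le\exp(-t\rho(n)^{-1/3-2\varepsilon}).$$
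This proves the first inequality of Theorem 1.

## 5. The lower bound on the survival probability

We make the system slightly supercritical by biasing a sparse set of sites that are never resampled. Only those biased sites that can affect a long path need to be paid for.

The following lemma is a version of the stability estimate of [GPS18, Section 8]. We include the short proof.

**Lemma 9.** Let $\omega\sim\mu$. Let $Z$ be an independent set containing each site independently with probability at most $z$. Let $W(r,R)$ be the probability that some configuration agreeing with $\omega$ off $Z$ lies in $A_4(0;r,R)$. There are constants $c_0,C_3>0$ such that $z\rho(\ell)\le c_0$ implies
$$W(r,R)\le C_3\,\alpha_4(r,R)\qquad\text{for }1\le r\le R\le\ell.$$

*Proof.* We use induction on $R$ and, for fixed $R$, downward induction on $r$. Radii are rounded to integers. The case $R\le100r$ holds if $C_3$ is large.

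Let $R>100r$, and take a configuration witnessing the event. Restore the sites of $A(0;8r,R/8)$ to their $\omega$-values, one at a time. If $A_4(0;r,R)$ survives, then $\omega\in A_4(0;8r,R/8)$.

Otherwise it is destroyed by changing some $x\in Z$. By (R), the configuration just before this change lies in $A_4(x;1,|x|/4)$. It also lies in $A_4(0;r,|x|/2)$ and $A_4(0;2|x|,R)$. These three annuli are disjoint and do not contain $x$. Hence
$$W(r,R)\le\alpha_4(8r,R/8)+z\sum_{8r\le|x|\le R/8}W(r,|x|/2)\,W(1,|x|/4)\,W(2|x|,R).$$

By (1), $\sum_{1\le|x|\le\ell}\alpha_4(1,|x|)\le C\rho(\ell)$. The induction hypothesis and quasi-multiplicativity now give
$$W(r,R)\le C\alpha_4(r,R)\big(1+C_3^3z\rho(\ell)\big).$$
Take $C_3\ge2C$ and $c_0=C_3^{-3}$. ∎

Fix a small $\varepsilon>0$. Suppose first that $t$ is large and that $T=t/\rho(n)\le c_*$, where $c_*$ is a small constant. Let $\ell$ be the largest integer with $2T\rho(\ell)\le c_0$. Then $\rho(\ell)\asymp1/T$, and (1) gives
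$$ct\le n/\ell\le Ct^{4/3+\varepsilon}.\tag{20}$$

Extend the parametrization of $\mathcal Q$ to a homeomorphism of the plane. Let $\mathcal Q'$ be the image of $[-1,2]\times[\frac13,\frac23]$. We work in a set of $O(n^2)$ sites containing the $n$-neighbourhood of $n\mathcal Q\cup n\mathcal Q'$.

Let $Y$ be the set of sites resampled during $[0,T]$. Put each site outside $Y$ into a set $X$, independently with probability $T$. The set $Z=X\cup Y$ is independent of $\omega_0$ and has density at most $2T$.

Call $x\in X$ *important* if its hexagon meets $n\mathcal Q'$ and some configuration agreeing with $\omega_0$ off $Z$ lies in $A_4(x;1,\ell)$. The set of important sites does not depend on the colours of the sites in $X$. The annulus excludes $x$, so Lemma 9 bounds the expected number of important sites by
$$Cn^2T\alpha_4(1,\ell)\le C(n/\ell)^2.$$

Put $u=t^{-1+\varepsilon}$, and define two new laws.

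- Under $\mathbb P'$, every site of $X$ is open with probability $\frac12+u$.
- Under $\mathbb P''$, only the important sites receive this bias.

Everything else is unchanged. Couple the corresponding processes $\omega'$ and $\omega''$ so that they differ only at unimportant sites of $X$.

Biasing one fair bit costs relative entropy at most $4u^2$. By (20),
$$\operatorname{KL}(\mathbb P''\|\mathbb P)\le Cu^2(n/\ell)^2\le Ct^{2/3+4\varepsilon}.\tag{21}$$

**The fully biased process keeps a crossing.** Divide $[0,T]$ into at most $5t$ intervals of length at most $uT/4$. Under $\mathbb P'$, the sites that are open throughout a given interval form a Bernoulli percolation. Its parameter is at least
$$\frac12+uTe^{-T}-\frac{uT}4\ge p:=\frac12+\frac{t^\varepsilon}{4\rho(n)}.$$
By (F3) and (1), $n/L(p)\ge ct^\varepsilon$.

Suppose that, in this percolation, the hexagons meeting $n\mathcal Q'$ contain no open path between its two ends. Then they contain a closed path of diameter at least $cn$. Such a path crosses, in the short direction, one of boundedly many parallelograms of size comparable to $n$. By (F3), this has probability at most $C\exp(-ct^\varepsilon)$.

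A union bound over the intervals shows that, with probability at least $1/2$, the configuration $\omega'_v$ has an open path between the ends of $n\mathcal Q'$ for every $v\in[0,T]$.

**Removing the bias at unimportant sites.** Fix $v$ and such a path $\Gamma$. Start from the configuration equal to $\omega'_v$ on $\Gamma$ and to $\omega''_v$ elsewhere. One at a time, give their $\omega''_v$-values to the sites of $\Gamma$ at distance more than $\ell$ from both endpoints.

Every intermediate configuration agrees off $Z$ with the common initial configuration. Every site $x$ that changes is an unimportant site of $X$, so $A_4(x;1,\ell)$ fails at that moment. By (R), the current open path can be rerouted inside $\Lambda(x,\ell)$ to avoid $x$.

At the end we have a path with the same endpoints as $\Gamma$, lying within distance $\ell$ of $\Gamma$. It is open in $\omega''_v$, except possibly within distance $\ell$ of its endpoints. By (20), $\ell/n$ is small when $t$ is large. So this path contains an open crossing of $n\mathcal Q$. Therefore
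$$\mathbb P''(\tau_n>t)\ge1/2.$$

**Change of measure.** For every event $A$,
$$\mathbb P''(A)\log\frac1{\mathbb P(A)}\le\operatorname{KL}(\mathbb P''\|\mathbb P)+\log2.$$
Together with (21), this gives
$$\mathbb P(\tau_n>t)\ge\exp(-Ct^{2/3+4\varepsilon})\qquad\text{for }t_0(\varepsilon)\le t\le c_*\rho(n).\tag{22}$$

**Larger times.** Let $S_t$ be the semigroup of the rescaled process killed on leaving $\mathcal C_n$. As in [LLL],
$$\mathbb P(\tau_n>t)=\langle\mathbf 1_{\mathcal C_n},S_t\mathbf 1_{\mathcal C_n}\rangle=\int e^{-\xi t}\,\mathfrak m_n(d\xi),\tag{23}$$
where the spectral measure $\mathfrak m_n$ has mass at most one. Jensen's inequality gives
$$\mathbb P(\tau_n>t)\ge\mathbb P(\tau_n>t')^{t/t'}\qquad\text{for }t\ge t'.$$
Take $t'=c_*\rho(n)$ and apply (22). Since $\varepsilon$ is arbitrary, this proves the second inequality of Theorem 1. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** By [GPS18], the rescaled dynamics converges in law in the Skorokhod space of paths with values in the compact quad-crossing space of [SS]. Their time normalization agrees with ours up to bounded factors.

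In the quad-crossing space, the set of configurations crossing a given quad is closed. It lies in the interior of the set of configurations crossing any strictly easier quad. Choose $\mathcal Q^+$ strictly harder to cross than $\mathcal Q$, and $\mathcal Q^-$ strictly easier.

Let $\pi(t)$ be the probability in Corollary 2. Skorokhod's representation theorem gives, for a constant $C$ and all $t\ge1$,
$$\limsup_n\mathbb P\big(\tau_n(\mathcal Q^+)>Ct\big)\le\pi(t)\le\liminf_n\mathbb P\big(\tau_n(\mathcal Q^-)>t/C\big).$$
Apply Theorem 1 to $\mathcal Q^+$ and $\mathcal Q^-$. ∎

**Proof of Corollary 3.** The smallest eigenvalue has a nonnegative eigenfunction, so it belongs to the support of $\mathfrak m_n$. By (23), it equals $\lim_{t\to\infty}-t^{-1}\log\mathbb P(\tau_n>t)$. By Theorem 1 this is $\rho(n)^{-1/3+o(1)}$, which proves part 1.

For part 2, let $\alpha>1/2$ and put $a=1/(1+\alpha)<2/3$. Theorem 1 gives $\mathbb P(\tau_n>t)\le Ce^{-t^a}$ for all $t\ge0$ and all large $n$. Normalize $f$ so that $\|f\|_2=1$. Jensen's inequality for the spectral measure of $f$ gives
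$$e^{-t\mathcal E_n(f)}\le\langle f,S_tf\rangle\le\|f\|_\infty^2\,\mathbb P(\tau_n>t)\le C\|f\|_\infty^2e^{-t^a}.$$
Choose $t^a=C'\log(e\|f\|_\infty^2)$, with $C'$ large. Then
$$\mathcal E_n(f)\ge\tfrac12t^{a-1}\ge c\log^{-\alpha}(e\|f\|_\infty^2),$$
which is the required inequality.

Conversely, suppose that the inequality holds for some $\alpha\ge0$, uniformly in large $n$. Put $f_t=S_t\mathbf 1_{\mathcal C_n}$ and
$$y(t)=\|f_t\|_2^2=\mathbb P(\tau_n>2t).$$
Since $\|f_t\|_\infty\le1$,
$$y'=-2\mathcal E_n(f_t)\le-c\,y\log^{-\alpha}(e/y).$$
Integrating gives $\log(e/y(t))\ge ct^{1/(1+\alpha)}$. Theorem 1 then forces $1/(1+\alpha)\le2/3$, that is, $\alpha\ge1/2$. ∎
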